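# A sharp and stable shadow inequality for real, complex and quaternionic Grassmannians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ibiapina, Gomes, Pio, Belo and Ferreira proved that caps minimize the orthogonal neighborhood in $\mathbb{RP}^{n-1}$. We extend their theorem to a Kruskal–Katona inequality between any two Grassmannians of $\mathbb R^n$, $\mathbb C^n$ or $\mathbb H^n$, and add a remainder term with the optimal exponent. The remainder term is new even in their case. We deduce Montina's complex double-cap conjecture. We also determine, for every fixed $m$, the exponential decay rate of the largest measure of a spherical set with no $m$ pairwise orthogonal vectors.

## 1. Introduction

Let $\mathbb F\in\{\mathbb R,\mathbb C,\mathbb H\}$, $\beta=\dim_{\mathbb R}\mathbb F$ and $n\ge3$. Scalars act on $\mathbb F^n$ from the right. Let $\mathrm{Gr}_k$ be the space of $k$-dimensional subspaces of $\mathbb F^n$, with the probability measure $\mu_k$ invariant under the unitary group $\mathsf U$ of $\mathbb F^n$. Write $P_E$ for the orthogonal projection onto $E$.

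For $1\le k<l\le n-1$, the *shadow* of $A\subset \mathrm{Gr}_k$ is
$$\partial_lA=\{F\in \mathrm{Gr}_l: F\supset E\text{ for some }E\in A\}.$$
If it is not measurable, $\mu_l(\partial_lA)$ denotes its inner measure.

For a unit vector $z$ and $t\in[0,1]$, define the *cap*
$$C_k(z,t)=\{E\in \mathrm{Gr}_k:|P_Ez|^2\ge t\}.$$
Since $|P_Ez|^2$ has a beta distribution, its measure is
$$\varphi_k(t)=\frac1{B\big(\frac{\beta k}2,\frac{\beta(n-k)}2\big)}\int_t^1\tau^{\frac{\beta k}2-1}(1-\tau)^{\frac{\beta(n-k)}2-1}\,d\tau .$$
For $E\subset F$ we have $|P_Ez|\le|P_Fz|$, with equality if $P_Fz\in E$. Hence $\partial_lC_k(z,t)=C_l(z,t)$, and a cap of measure $p$ has a shadow of measure
$$g_{k,l}(p)=\varphi_l(\varphi_k^{-1}(p)).$$

### Previous results

- Ibiapina, Gomes, Pio, Belo and Ferreira [1, Theorem 1.1] proved $\mu_l(\partial_lA)\ge g_{k,l}(\mu_k(A))$, with rigidity, for $(\mathbb F,k,l)=(\mathbb R,1,n-1)$. Their orthogonal neighborhood is the set of normals to members of $\partial_{n-1}A$. This settled Witsenhausen's problem [2] and Kalai's double-cap conjecture [3]. Their stability theorem has no rate, and they point out that their argument does not provide one.
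- For the real subspaces meeting a spherical *convex* body, these comparisons are inequalities between quermassintegrals. See Gao, Hug and Schneider [4] for $(k,l)=(1,n-1)$, Hug and Reichenbacher [5] for stability in that case, and [6] for other indices.
- For arbitrary sets and other $(\mathbb F,k,l)$, we know of no sharp bound. Averaging gives $\mu_l(\partial_lA)\ge\mu_k(A)$, as in the continuous Sperner theorem of Klain and Rota [7].
- Montina [8, Conjecture 2] conjectured that a subset of the unit sphere of $\mathbb C^n$ with no orthogonal pair has measure at most $2^{1-n}$.
- Zakharov [9] proved that a subset of $S^{n-1}$ with no $m$ pairwise orthogonal vectors has measure at most $\exp(-c\min\{\sqrt n,n/m\})$. He noted that this leaves a gap to the double-cap construction for $m\lesssim\sqrt n$.

### New results

For measurable $A\subset\mathrm{Gr}_k$, put
$$\operatorname{asym}(A)=\inf\{\mu_k(A\triangle C): C\text{ a cap},\ \mu_k(C)=\mu_k(A)\}.$$

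**Theorem 1.** Let $1\le k<l\le n-1$.

1. Every measurable $A\subset \mathrm{Gr}_k$ satisfies $\mu_l(\partial_lA)\ge g_{k,l}(\mu_k(A))$.
2. For each $p_0\in(0,\frac12)$ there is $c=c(n,p_0)>0$ such that, whenever $p_0\le\mu_k(A)\le1-p_0$,
$$\boxed{\ \mu_l(\partial_lA)\ \ge\ g_{k,l}(\mu_k(A))+c\,\operatorname{asym}(A)^2.\ }$$
In particular, for $0<\mu_k(A)<1$, equality in part 1 forces $A$ to be a cap up to a null set.
3. For every $\mathbb F,n,k,l$ and every prescribed measure in $(0,1)$, the exponent $2$ cannot be lowered.

The case $(\mathbb R,1,n-1)$ of part 1 and its equality case form the main theorem of [1]. Part 2 gives the optimal rate $\eta=c\,\varepsilon^2$ in the stability theorem of [1]. Our constant $c$ is not explicit.

**Corollary 2.**

1. Let $j,k\ge1$ and $j+k<n$. Suppose $A\subset\mathrm{Gr}_k$ and $B\subset\mathrm{Gr}_j$ have measures $\varphi_k(t)$ and $\varphi_j(t')$, and no member of $A$ is orthogonal to a member of $B$. Then $t+t'\ge1$. In $\mathbb{CP}^{n-1}$ this reads
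$$\mu_1(A)^{1/(n-1)}+\mu_1(B)^{1/(n-1)}\le1 .$$
2. If $2k<n$ and a measurable $A\subset \mathrm{Gr}_k$ has no two orthogonal members, then, for some $c=c(n)>0$,
$$\mu_k(A)\le\varphi_k(\tfrac12)-c\,\inf_z\mu_k\big(A\triangle C_k(z,\tfrac12)\big)^2 .$$
In particular, the largest measure of a subset of the unit sphere with no orthogonal pair is $2^{1-n}$ in $\mathbb C^n$, as Montina conjectured, and $n4^{1-n}$ in $\mathbb H^n$.

Let $\alpha_{\mathbb F}(n,m)$ be the supremum of the measures of subsets of the unit sphere of $\mathbb F^n$ with no $m$ pairwise orthogonal vectors. The next result uses Theorem 1 with $l=\lfloor n/m\rfloor$.

**Theorem 3.** For $2\le m\le n$, with an absolute implied constant,
$$\log\alpha_{\mathbb F}(n,m)=\frac{\beta n}2\log\Big(1-\frac1m\Big)+O\Big(\sqrt{\frac{n\log m}{m}}\Big).$$

Thus $\alpha_{\mathbb R}(n,m)^{1/n}\to\sqrt{1-1/m}$ for every fixed $m$. Using Theorem 3 for $m\le\sqrt n$ and large $n$, and [9] otherwise, gives $\alpha_{\mathbb R}(n,m)\le e^{-cn/m}$ for all $2\le m\le n$. This closes the gap noted in [9].

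### Method and credit

From [1] we take the use of projective deformations, of the moment matrix and its cap bound, and of weak compactness. The last of these goes back to DeCorte and Pikhurko [10]. Lemma 6 extends the contraction identity of [1]. It is a system of Hua type for Poisson integrals; compare [11].

The main new ingredient is the exact equation (7) for the deficit. Hopf's maximum principle applied to it gives the inequality. Restricted to a family of deformations that keep a given cap round, it becomes an elliptic equation, and a barrier gives stability. Measuring asymmetry by the deficit of a moment has a precedent in Gaussian isoperimetry [12, 13].

### Conventions

We write $\langle x,y\rangle=\operatorname{Re}x^*y$, and $\operatorname{tr}$ for the real part of the trace. Hermitian matrices carry the inner product $\operatorname{tr}(HH')$. All determinants are those of the underlying *real* linear maps. We abbreviate $g=g_{k,l}$. In Sections 2–6, the letters $c,c_i,K$ denote positive constants depending only on $n$ and $p_0$.

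## 2. Caps and moments

Define $D:(0,1)\to(0,\infty)$ by $D(\varphi_k(t))=-t(1-t)\varphi_k'(t)$. At $p=\varphi_k(t)$, the slope $g'(p)=\varphi_l'(t)/\varphi_k'(t)$ is a positive constant times $(t/(1-t))^{\beta(l-k)/2}$. Logarithmic differentiation gives
$$D'(p)=\frac\beta2(nt-k),\qquad g''(p)=-\frac{\beta(l-k)}{2D(p)}\,g'(p). \tag{1}$$

For measurable $f:\mathrm{Gr}_k\to[0,1]$, define the trace-free Hermitian matrix
$$M(f)=\frac\beta2\int f(E)\,(nP_E-kI)\,d\mu_k(E).$$
If $p=\int f\in(0,1)$, put $N(f)=M(f)/D(p)$, and let $\gamma(f)$ be the largest eigenvalue of $N(f)$. For a cap $C=C_k(z,t)$, put
$$\varepsilon(f,C)=\frac{\beta n}2\int|f-\mathbf 1_C|\cdot\big||P_Ez|^2-t\big|\,d\mu_k .$$

**Lemma 4.** Let $p=\int f\in(0,1)$, $N=N(f)$ and $\gamma=\gamma(f)$.

(a) If $C=C_k(z,t)$ has measure $q\in(0,1)$, then $N(\mathbf 1_C)=(nzz^*-I)/(n-1)$ and
$$D(p)\,\langle(I-N)z,z\rangle=\varepsilon(f,C)+D(p)-D(q)-D'(q)(p-q). \tag{2}$$

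(b) We have $0\le\gamma\le1$ and $\operatorname{tr}N^2\le n(n-1)\gamma^2$.

(c) Let $z$ be a unit eigenvector for $\gamma$, and let $C$ be the cap of measure $p$ with axis $z$. Then $\varepsilon(f,C)=D(p)(1-\gamma)$. If $p\in[p_0,1-p_0]$, then $\|f-\mathbf 1_C\|_1^2\le K(1-\gamma)$.

*Proof.* (a) Since $D(0+)=0$, integrating the first formula in (1) over $(0,q)$ gives $\langle M(\mathbf 1_C)z,z\rangle=D(q)$. The matrix $M(\mathbf 1_C)$ commutes with all unitary maps preserving $z\mathbb F$, so it is a real combination of $zz^*$ and $I$. It has trace zero, and this determines it.

Next, write
$$\tfrac\beta2(n|P_Ez|^2-k)=D'(q)+\tfrac{\beta n}2(|P_Ez|^2-t)$$
and integrate against $f-\mathbf 1_C$. Since $(f-\mathbf 1_C)(|P_Ez|^2-t)\le0$, we get
$$\langle M(f)z,z\rangle-D(q)=D'(q)(p-q)-\varepsilon(f,C),$$
which is (2).

(b) Taking $q=p$ in (2) gives $\gamma\le1$. The eigenvalues $\lambda_i$ of $N$ sum to zero, so $\gamma\ge0$ and
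$$n\gamma^2+\operatorname{tr}N^2=\sum_i(\gamma-\lambda_i)^2\le\Big(\sum_i(\gamma-\lambda_i)\Big)^2=n^2\gamma^2.$$

(c) The first claim is (2) with $q=p$. The density of $|P_Ez|^2$ is bounded near $t$, so the set where $\big||P_Ez|^2-t\big|\le r$ has measure at most $Kr$ for every $r>0$. Hence $\|f-\mathbf 1_C\|_1\le Kr+\varepsilon(f,C)/r$. Optimize in $r$. ∎

## 3. Admissible pairs

Let $\nu$ be the $\mathsf U$-invariant probability measure on the manifold of flags $E\subset F$, with $E\in\mathrm{Gr}_k$ and $F\in\mathrm{Gr}_l$. Its marginals are $\mu_k$ and $\mu_l$. Let $Rf(F)$ be the average of $f$ over the $k$-subspaces of $F$. Then $R:L^2(\mu_k)\to L^2(\mu_l)$ is a contraction.

Call a pair of measurable functions $f:\mathrm{Gr}_k\to[0,1]$ and $h:\mathrm{Gr}_l\to[0,1]$ *admissible* if
$$\int f(E)(1-h(F))\,d\nu=\int Rf\cdot(1-h)\,d\mu_l=0 .$$
Its *deficit* is $\delta(f,h)=\int h-g(\int f)$.

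**Lemma 5.** The set $\mathcal A$ of admissible pairs is weakly compact in $L^2(\mu_k)\times L^2(\mu_l)$.

*Proof.* It suffices to show that $R$ is compact, because the defining condition then passes to weak limits. Since $R$ factors through $L^2(\mu_{k+1})$, we may take $l=k+1$. Then $R^*R$ is the Markov operator of the following walk: from $E$, choose a uniform $F\supset E$, and then a uniform $E'\subset F$.

Start at $E_0$, and use the chart of graphs of linear maps $X:E_0\to E_0^\perp$. If $E$ is the graph of $X$, then $F=E\oplus(F\cap E_0^\perp)$, and the line $F\cap E_0^\perp$ has an absolutely continuous law. A standard Gaussian vector $w$ on this line therefore has an absolutely continuous law in $E_0^\perp$. Almost surely $w\notin E'$. In that case $E'$ is the graph of $X+w\xi^*$, where $\xi\in E_0$ has an absolutely continuous conditional law.

After $k$ steps the walk is at the graph of $\sum_{i=1}^kw_i\xi_i^*$, and $(w_i,\xi_i)_{i\le k}$ has an absolutely continuous joint law. Almost every $(\xi_i)$ is a basis of $E_0$, and then $(w_i)\mapsto\sum w_i\xi_i^*$ is a real linear isomorphism onto the chart. By Fubini's theorem, the $k$-step law is absolutely continuous.

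Lifted to the compact group $\mathsf U$, the operator $(R^*R)^k$ is thus convolution with an integrable function. Approximating that function in $L^1$ by bounded ones shows that $(R^*R)^k$ is a norm limit of Hilbert–Schmidt operators. So it is compact. By the spectral theorem $R^*R$ is compact, and hence so is $R$. ∎

## 4. An equation for the deficit

Let $\mathcal P$ be the cone of positive definite Hermitian matrices. For $S\in\mathcal P$, write $S_E=P_ES|_E$. If $T^*T=S$, the map $E\mapsto TE$ of $\mathrm{Gr}_k$ has Jacobian
$$J_S(E)=(\det S)^{k/2}(\det S_E)^{-n/2}. \tag{3}$$
Indeed, on the tangent space $\operatorname{Hom}(E,\mathbb F^n/E)$ its differential is $X\mapsto\bar TX(T|_E)^{-1}$, where $\bar T$ is the induced map of quotients. The absolute determinant of this map is $|\det\bar T|^k\,|\det T|_E|^{-(n-k)}$. Substituting $|\det T|_E|^2=\det S_E$ and $|\det\bar T|^2=\det S/\det S_E$ gives (3).

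For $f:\mathrm{Gr}_k\to[0,1]$, put
$$f^S(E)=f(S^{-1/2}E),\qquad a_f(S)=\int f^S\,d\mu_k=\int fJ_S\,d\mu_k .$$
The function $a_f$ is real analytic on $\mathcal P$ and may be differentiated under the integral. If $0<\int f<1$, then $0<a_f<1$ everywhere. Applying (3) to $T=S'^{1/2}S^{1/2}$ gives
$$a_f(S^{1/2}S'S^{1/2})=a_{f^S}(S'). \tag{4}$$

For a smooth function $u$ on $\mathcal P$, put $u_S(H)=u(S^{1/2}(I+H)S^{1/2})$. Let $\nabla u(S)$ denote the gradient of $u_S$ at $H=0$. Given $y\in\mathbb F^n$ and a real orthonormal basis $e_1,\dots,e_{\beta n}$ of $\mathbb F^n$, set
$$H_j=ye_j^*+e_jy^*,\qquad L_yu(S)=\sum_j\frac{d^2}{d\tau^2}\Big|_{\tau=0}u_S(\tau H_j).$$
This does not depend on the basis. For Hermitian $\Gamma$ we have $\operatorname{tr}(\Gamma H_j)=2\langle\Gamma y,e_j\rangle$, so
$$\sum_j\operatorname{tr}(\Gamma H_j)^2=4|\Gamma y|^2. \tag{5}$$

**Lemma 6.** With $\kappa_k=2\beta(n-k-1)+4$,
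$$\nabla a_f(S)=-M(f^S),\qquad L_ya_f(S)=\kappa_k\langle M(f^S)y,y\rangle. \tag{6}$$

*Proof.* By (4) and homogeneity, we may take $S=I$ and $|y|=1$. Write $P=P_E$. Expanding (3) gives
$$\log J_{I+H}(E)=-\tfrac\beta2\operatorname{tr}((nP-kI)H)+\tfrac\beta4\big(n\|PHP\|^2-k\|H\|^2\big)+O(\|H\|^3).$$
This proves the first formula. It also shows that the second derivative of $J$ in the direction $H$ is
$$\tfrac{\beta^2}4\big[\operatorname{tr}((nP-kI)H)\big]^2+\tfrac\beta2\big(n\|PHP\|^2-k\|H\|^2\big).$$

Put $x=Py$. By (5), the first term summed over $H=H_j$ equals $\beta^2(n(n-2k)|x|^2+k^2)$. For the second term, use
$$\|xe^*+ex^*\|^2=2|x|^2|e|^2+2\operatorname{Re}\big((x^*e)^2\big).$$
Choose the basis adapted to $x\mathbb F\subset E\subset\mathbb F^n$. The squares of the standard real basis elements of $\mathbb F$ sum to $2-\beta$. Hence
$$\sum_j\|PH_jP\|^2=2|x|^2(\beta k+2-\beta),\qquad\sum_j\|H_j\|^2=2(\beta n+2-\beta).$$
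The total is
$$\beta^2\big(n(n-2k)|x|^2+k^2\big)+\beta n|x|^2(\beta k+2-\beta)-\beta k(\beta n+2-\beta)=\kappa_k\cdot\tfrac\beta2(n|x|^2-k).$$
Integrate against $f$. ∎

Invertible matrices act on the flag manifold by diffeomorphisms, so they preserve $\nu$-null sets. Therefore $(f^S,h^S)$ is admissible whenever $(f,h)$ is. Define
$$\mathcal H_yu=L_yu+\kappa_l\langle(\nabla u)y,y\rangle,\qquad\theta(p)=2\beta(l-k)g'(p)D(p)>0 .$$

**Proposition 7.** Let $(f,h)\in\mathcal A$ with $0<\int f<1$, and put $W(S)=\delta(f^S,h^S)$. For all $S\in\mathcal P$ and $y\in\mathbb F^n$, with $N=N(f^S)$,
$$\mathcal H_yW(S)=-\theta(a_f(S))\,\big(\langle Ny,y\rangle-|Ny|^2\big). \tag{7}$$
Moreover, $\operatorname{tr}\nabla W=0$.

*Proof.* We have $W=a_h-g(a_f)$, so its gradient is trace-free by (6). Lemma 6 on $\mathrm{Gr}_l$ gives $\mathcal H_ya_h=0$. On $\mathrm{Gr}_k$, with $M=M(f^S)$, it gives
$$\mathcal H_ya_f=(\kappa_k-\kappa_l)\langle My,y\rangle=2\beta(l-k)\langle My,y\rangle.$$
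By the chain rule, (5) and (1),
$$\mathcal H_y\,g(a_f)=2\beta(l-k)g'\langle My,y\rangle+4g''|My|^2=2\beta(l-k)g'\Big(\langle My,y\rangle-\frac{|My|^2}{D}\Big).$$
Substitute $M=DN$. ∎

## 5. The sharp inequality

**Lemma 8.** If $a_f\equiv p$ on $\mathcal P$, then $f=p$ almost everywhere.

*Proof.* First let $f$ be continuous. Fix $E_0\in\mathrm{Gr}_k$ and put $S_\lambda=\lambda P_{E_0}+P_{E_0^\perp}$. As $\lambda\downarrow0$, we have $S_\lambda^{-1/2}E\to E_0$ whenever $E\cap E_0^\perp=0$, which holds for almost every $E$. Thus $f(E_0)=\lim a_f(S_\lambda)=p$.

In general, let $\rho$ be a continuous probability density on $\mathsf U$. The function $f_\rho(E)=\int\rho(U)f(UE)\,dU$ is continuous, and $a_{f_\rho}(S)=\int\rho(U)a_f(USU^*)\,dU=p$. So $f_\rho\equiv p$. Now let $\rho$ run through an approximate identity. ∎

We use Hopf's strong maximum principle [14, Theorem 3.5] in the following form. Let $\mathcal L$ be a uniformly elliptic second-order operator on a connected open set, with bounded coefficients and no zeroth-order term. A $C^2$ function $u$ with $\mathcal Lu\le0$ that attains its minimum in that set is constant. No regularity of the coefficients is required.

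**Proposition 9.** We have $\delta\ge0$ on $\mathcal A$. If $\delta(f,h)=0$ and $0<\int f<1$, then $\gamma(f)=1$.

*Proof.* The deficit is weakly continuous, so by Lemma 5 it attains its minimum on $\mathcal A$. This minimum is at most $\delta(0,0)=0$. Let $(f,h)$ be any minimizer, and put $p=\int f$.

If $p=0$, then $\delta(f,h)\ge0$. If $p=1$, then $h=1$ almost everywhere and $\delta(f,h)=0$. Suppose now that $0<p<1$. The function $W$ of Proposition 7 has a global minimum at $I$. We show that $\gamma(f)=1$.

*The case $0<\gamma(f)<1$ is impossible.* At a minimum, $\nabla W=0$ and $L_yW\ge0$. But for a unit eigenvector $y$ belonging to $\gamma=\gamma(f)$, equation (7) gives $\mathcal H_yW(I)=-\theta(p)\gamma(1-\gamma)<0$.

*The case $\gamma(f)=0$ is impossible.* Write $\gamma_S=\gamma(f^S)$. By continuity, there is an open ball $\Omega$ about $I$, with closure in $\mathcal P$, on which $\gamma_S<n^{-2}$. For each $S\in\Omega$, choose an $\mathbb F$-orthonormal eigenbasis $y_1,\dots,y_n$ of $N(f^S)$, with $y_1$ belonging to $\gamma_S$. At the point $S$, set
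$$\mathcal L=\mathcal H_{y_1}+\sum_{i=1}^n\mathcal H_{y_i}.$$
This operator has bounded coefficients on $\Omega$. By (5), its principal symbol at a Hermitian matrix $\Xi$ is at least
$$4\sum_i|S^{1/2}\Xi S^{1/2}y_i|^2=4\|S^{1/2}\Xi S^{1/2}\|^2,$$
so it is uniformly elliptic. By (7), $\operatorname{tr}N=0$ and Lemma 4(b),
$$\mathcal LW=-\theta\,\big(\gamma_S-\gamma_S^2-\operatorname{tr}N^2\big)\le-\theta\,\gamma_S(1-n^2\gamma_S)\le0 .$$
By Hopf's principle, $W$ is constant on $\Omega$. The last display then forces $\gamma_S=0$ on $\Omega$, so $\nabla a_f=-M(f^S)=0$ there. By analyticity, $a_f\equiv p$ on $\mathcal P$, and Lemma 8 gives $f=p$ almost everywhere. Admissibility now gives $h=1$ almost everywhere. Thus $\delta(f,h)=1-g(p)>0$, a contradiction.

Hence $\gamma(f)=1$. By Lemma 4(c), $f$ is almost everywhere the indicator of a cap $C_k(z,t)$. If $|P_Fz|^2>t$, the subspaces $E\subset F$ with $|P_Ez|^2>t$ form a nonempty open set. So $Rf>0$, and therefore $h=1$, almost everywhere on $C_l(z,t)$. This gives $\delta(f,h)\ge0$.

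The minimum is therefore $0$. Every pair of deficit $0$ is a minimizer, so the second assertion has also been proved. ∎

## 6. Stability

**Proposition 10.** If $(f,h)\in\mathcal A$ and $p=\int f\in[p_0,1-p_0]$, then $\delta(f,h)\ge c\,(1-\gamma(f))$.

*Proof.* Put $\eta=1-\gamma(f)\in[0,1]$. We may assume $\eta>0$. For any fixed $\eta_0>0$, the admissible pairs with $p\in[p_0,1-p_0]$ and $\eta\ge\eta_0$ form a weakly compact set. By Proposition 9, $\delta$ has a positive lower bound on this set. It therefore suffices to treat $\eta\le\eta_0$, where $\eta_0=\eta_0(n,p_0)$ is chosen in Step 2.

Let $z$ and $C=C_k(z,t)$ be as in Lemma 4(c). Then
$$\varepsilon(f,C)=D(p)\eta,\qquad\|f-\mathbf 1_C\|_1\le K\sqrt\eta. \tag{8}$$

**Step 1: deformations that keep $C$ round.** Put $\zeta_0=z/\sqrt t$. For $\zeta\in\mathbb F^n$ near $\zeta_0$, define
$$S=S(\zeta)=I-\zeta_0\zeta_0^*+\zeta\zeta^*,\qquad y=y(\zeta)=S^{-1/2}\zeta .$$
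Thus $S(\zeta_0)=I$ and $y(\zeta_0)=\zeta_0$. Let $B_r$ be the closed ball of radius $r$ about $\zeta_0$. Fix $r_0=r_0(n,p_0)>0$ such that $S\succeq\frac12I$ and $|y|>1$ on $B_{r_0}$. By construction,
$$S^{1/2}(I-yy^*)S^{1/2}=I-\zeta_0\zeta_0^*. \tag{9}$$

The cap $C_\zeta=C_k(y/|y|,|y|^{-2})$ consists of the subspaces on which the form $I-yy^*$ is not positive definite. In particular $C_{\zeta_0}=C$, and (9) gives $S^{1/2}C=C_\zeta$.

Restrict the forms in (9) to $E$ and take determinants. This gives
$$\big|1-|P_{S^{1/2}E}\,y|^2\big|^\beta\det S_E=\big|1-|P_E\zeta_0|^2\big|^\beta .$$
Changing variables, we obtain
$$\varepsilon(f^S,C_\zeta)=\frac{\beta n}{2t|y|^2}\int|f-\mathbf 1_C|\cdot\big||P_Ez|^2-t\big|\,(\det S_E)^{-1/\beta}J_S(E)\,d\mu_k .$$
The extra factors are bounded below on $B_{r_0}$, so (8) yields
$$\varepsilon(f^S,C_\zeta)\ge c_1\eta. \tag{10}$$

**Step 2: the right side of (7) stays of order $\eta$.** Write
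$$p_\zeta=a_f(S),\qquad q_\zeta=a_{\mathbf 1_C}(S)=\mu_k(C_\zeta),\qquad N_\zeta=N(f^S),\qquad N^0_\zeta=N(\mathbf 1_{C_\zeta}).$$
Since $J_S\ge c$ on $B_{r_0}$, both $p_\zeta$ and $q_\zeta$ stay in a fixed compact subinterval of $(0,1)$.

The derivatives of $J_S(E)$ in $S$ are bounded on $S(B_{r_0})$, uniformly in $E$. By (8), the function $a_f-a_{\mathbf 1_C}$ and its first two derivatives are therefore at most $K\sqrt\eta$ there. We have $N_\zeta=-\nabla a_f(S)/D(a_f(S))$, and likewise for $N^0_\zeta$. Hence both
$$p_\zeta-q_\zeta\qquad\text{and}\qquad(N^0_\zeta-N_\zeta)y$$
are $K\sqrt\eta$-Lipschitz functions of $\zeta\in B_{r_0}$.

By Lemma 4(a), $N_\zeta^0y=y$. At $\zeta_0$ the two functions equal $0$ and $\eta\zeta_0$, respectively. Thus on $B_r$, for $r\le r_0$,
$$|p_\zeta-q_\zeta|\le Kr\sqrt\eta,\qquad|(I-N_\zeta)y|\le K(\eta+r\sqrt\eta). \tag{11}$$

Apply (2) to $f^S$ and $C_\zeta$. By (10), (11) and Taylor's theorem for $D$,
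$$\langle(I-N_\zeta)y,y\rangle\ge(c_2-Kr^2)\eta .$$
Using $N-N^2=(I-N)-(I-N)^2$ and (11) again, we get
$$\langle N_\zeta y,y\rangle-|N_\zeta y|^2\ge(c_2-Kr^2-K\eta)\,\eta .$$
The constants do not depend on $r$. Fix $r$ and $\eta_0$ so small that the bracket is at least $c_2/2$. Then (7) gives
$$\mathcal H_{y(\zeta)}W(S(\zeta))\le-c_3\eta\qquad(\zeta\in B_r). \tag{12}$$

**Step 3: a barrier.** Put $w(\zeta)=W(S(\zeta))$. By Proposition 9, $w\ge0$. For functions $v$ on $B_r$, define the elliptic operator
$$\mathcal Ev(\zeta)=\sum_j\frac{d^2}{d\tau^2}\Big|_{0}v\big(\zeta+\tau S(\zeta)^{1/2}e_j\big)+\frac{\kappa_l}2\,\frac d{d\tau}\Big|_0v\big((1+\tau)\zeta\big).$$
Its coefficients are bounded. Direct expansion gives
$$\begin{aligned}
S(\zeta+\tau S^{1/2}e_j)&=S^{1/2}\big(I+\tau H_j+\tau^2e_je_j^*\big)S^{1/2},\\
S((1+\tau)\zeta)&=S^{1/2}\big(I+(2\tau+\tau^2)yy^*\big)S^{1/2}.
\end{aligned}$$
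Since $\sum_je_je_j^*=\beta I$ and $\operatorname{tr}\nabla W=0$, it follows from (12) that
$$\mathcal Ew=L_yW+2\beta\operatorname{tr}\nabla W+\kappa_l\langle(\nabla W)y,y\rangle=\mathcal H_yW\le-c_3\eta .$$

Let $\chi(\zeta)=r^2-|\zeta-\zeta_0|^2$, so that $|\mathcal E\chi|\le K$. Put $\lambda=c_3\eta/(2K)$. Then $\mathcal E(w-\lambda\chi)<0$, so $w-\lambda\chi$ has no interior minimum in $B_r$. On the boundary it equals $w\ge0$. Hence
$$\delta(f,h)=w(\zeta_0)\ge\lambda r^2=c\,\eta .\qquad∎$$

**Proof of Theorem 1, parts 1 and 2.** Choose a $\sigma$-compact $A_0\subset A$ of the same measure. Its shadow is $\sigma$-compact and lies in $\partial_lA$. The pair $(\mathbf 1_{A_0},\mathbf 1_{\partial_lA_0})$ is admissible. Proposition 9 gives part 1. Proposition 10 and Lemma 4(c) give part 2. ∎

## 7. Optimality of the exponent

We prove part 3 of Theorem 1. Fix $p=\varphi_k(t)\in(0,1)$. Let $z$ be the first coordinate vector, $C=C_k(z,t)$, and $H=\operatorname{diag}(0,1,-1,0,\dots,0)$.

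By (6) and Lemma 4(a), the function $a_{\mathbf 1_C}(\exp(sH+\sigma zz^*))$ has, at the origin, derivative $0$ in $s$ and $-D(p)\ne0$ in $\sigma$. The implicit function theorem gives a smooth $\sigma(s)=O(s^2)$ such that
$$A_s=S_s^{1/2}C,\qquad S_s=\exp(sH+\sigma(s)zz^*),$$
has measure $p$ for small $s$.

Since $\partial_lA_s=S_s^{1/2}C_l(z,t)$, the deficit $\mu_l(\partial_lA_s)-g(p)$ is smooth in $s$. It is nonnegative and vanishes at $0$, so it is $O(s^2)$. It remains to show that $\operatorname{asym}(A_s)\ge c|s|$.

Put $\psi(E)=\langle HP_Ez,P_Ez\rangle$. Exchanging the second and third coordinates shows that $\int_C\psi\,d\mu_k=0$. Along $e^{sH/2}E$, the projection $P=P_E$ has initial velocity $\frac12((I-P)HP+PH(I-P))$. As $Hz=0$, the function $b(E)=|P_Ez|^2$ has initial velocity $-\psi(E)$. The first variation formula for the smooth domain $C=\{b\ge t\}$ gives
$$\frac d{ds}\Big|_0\int_{A_s}\psi\,d\mu_k=\int_{\{b=t\}}\frac{\psi^2}{|\operatorname{grad}b|}>0. \tag{13}$$
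The integral is positive because $\psi(E)=t(1-t)$ when $P_Ez=(t,\sqrt{t(1-t)},0,\dots,0)$.

Now let $C'=C_k(z',t)$ be any cap of measure $p$, and put $d=\mu_k(A_s\triangle C')$. The matrix $M(\mathbf 1_{A_s})$ is smooth in $s$, so Lemma 4(a) gives
$$\|z'z'^*-zz^*\|\le K\|M(\mathbf 1_{C'})-M(\mathbf 1_C)\|\le K(d+|s|).$$
The function $z'\mathbb F\mapsto\int_{C'}\psi\,d\mu_k$ is smooth on $\mathrm{Gr}_1$ and vanishes at $z\mathbb F$. It is invariant under the reflection $I-2zz^*$, whose differential at $z\mathbb F$ is $-\mathrm{id}$. So its derivative also vanishes there. Consequently
$$\Big|\int_{A_s}\psi\,d\mu_k\Big|\le d+K(d+|s|)^2 .$$
Together with (13), this gives $d\ge c|s|$ for small $s$, uniformly in $C'$. ∎

## 8. Orthogonality

Upper bounds pass from $\mathrm{Gr}_1$ to the unit sphere. Given a measurable spherical set, take a $\sigma$-compact subset of equal measure and pass to the lines it spans. This does not decrease the measure and creates no orthogonality.

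**Proof of Corollary 2.** Put $l=n-j$. The set $\{F^\perp:F\in B\}$ is disjoint from $\partial_lA$. By Theorem 1,
$$\varphi_j(t')\le1-\varphi_{n-j}(t)=\varphi_j(1-t),$$
so $t'\ge1-t$. Over $\mathbb C$ we have $\varphi_1(t)=(1-t)^{n-1}$, which gives the stated form.

For part 2, put $p=\mu_k(A)$, $p_*=\varphi_k(\frac12)$ and $g=g_{k,n-k}$. Part 1 gives $p\le p_*$. If $p\le p_*/2$, the claim holds with $c=p_*/2$. Otherwise, Theorem 1 and the identity $p_*+g(p_*)=1$ give
$$c\operatorname{asym}(A)^2\le1-p-g(p)\le K(p_*-p).$$
Enlarging a cap from measure $p$ to measure $p_*$ changes it by $p_*-p$, and the claim follows.

By Bessel's inequality, the open cap $\{|P_Ez|^2>\frac12\}$ has no two orthogonal members, so $p_*$ is attained. Finally, $\varphi_1(\frac12)=2^{1-n}$ over $\mathbb C$. Over $\mathbb H$ we have $\varphi_1(t)=(1-t)^{2n-2}(1+(2n-2)t)$, so $\varphi_1(\frac12)=n4^{1-n}$. ∎

**Proof of Theorem 3.** All constants in this proof are absolute. Put $x=n/m\ge1$ and $\Delta=\sqrt{x\log m}$. Note that $1+\log x=O(\Delta)$.

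*Lower bound.* By Bessel's inequality, the open cap $\{|P_Ez|^2>1/m\}\subset\mathrm{Gr}_1$ has no $m$ pairwise orthogonal members. Integrating the beta density over $[\frac1m,\frac1m+\frac1{2n}]$ gives
$$\varphi_1(1/m)\ge c\,x^{\beta/2-1}(1-1/m)^{\beta n/2}.$$

*Upper bound.* We use the following tail bounds [15, Lemma 2.2]. Let $X$ be the squared length of the projection of a uniform unit vector of $\mathbb R^d$ onto a $j$-dimensional subspace, where $j<d$. Then $\mathbb P(X\le\lambda j/d)$ for $0<\lambda<1$, and $\mathbb P(X\ge\lambda j/d)$ for $1<\lambda<d/j$, are at most
$$\lambda^{j/2}\Big(\frac{d-\lambda j}{d-j}\Big)^{(d-j)/2}\le e^{j(1-\lambda+\log\lambda)/2}. \tag{14}$$
For $\lambda<1$, the right side is at most $e^{-j(1-\lambda)^2/4}$.

Let $A\subset\mathrm{Gr}_1$ be $\sigma$-compact with no $m$ pairwise orthogonal members, and write $\mu_1(A)=\varphi_1(t)$. Put $l=\lfloor x\rfloor$. Apply a uniformly random unitary map to $m$ pairwise orthogonal $l$-subspaces. At least one of the images contains no member of $A$. Taking expectations and using Theorem 1,
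$$\varphi_l(t)\le\mu_l(\partial_lA)\le1-\frac1m .$$
For $l=1$, read $\partial_1A=A$.

If $nt<l$, then (14), with $d=\beta n$ and $j=\beta l$, gives $1/m\le\exp(-\beta(l-nt)^2/(4l))$. So in all cases $nt\ge l-2\sqrt{l\log m}$. Hence
$$t\ge t_0:=\frac1m-\frac{1+2\Delta}n .$$

If $nt_0\le1$, then $x=O(\Delta)$, and the upper bound follows from $\mu_1(A)\le1$. Otherwise, (14) with $j=\beta$ and $\lambda=nt_0\le x$ gives
$$\mu_1(A)\le\varphi_1(t_0)\le(ex)^{\beta/2}(1-t_0)^{\beta(n-1)/2}.$$
Since $\log(1-t_0)\le\log(1-\frac1m)+2(1+2\Delta)/n$, taking logarithms finishes the proof. ∎
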